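\documentclass[a4paper,11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\fA}{\mathfrak A}
\newcommand{\fB}{\mathfrak B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cS}{\mathcal S}
\newcommand{\IM}[1]{\equiv^{\mathrm{IM}}_{#1,\mathbb P}}
\newcommand{\LA}[1]{\mathrm{LA}^{#1}(\mathbb P)}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\wt}{wt}

\title{The Dimension of the Invertible-Map Equivalences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
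\maketitle

\begin{abstract}
The invertible-map equivalences $\IM k$ strengthen the Weisfeiler-Leman method by linear
algebra in all prime characteristics. Dawar, Grädel, and Lichter proved that no fixed $k$
makes them a complete isomorphism test. Their lower bound on $k$ is sub-logarithmic in the
size of the structures, and they asked whether it can be improved.

We determine the optimal bound. For every fixed $r\ge3$, the least $k$ for which $\IM k$ is
isomorphism on all structures of arity at most $r$ with at most $n$ elements is
$\Theta(\sqrt n)$. This combines two results.
\begin{itemize}
\item There are non-isomorphic $\IM k$-equivalent ternary structures with $O(k^2)$ elements.
\item Every $n$-element structure of bounded arity, and in particular every graph, is
determined up to isomorphism by its $\IM k$-class for some $k=O(\sqrt n)$. Thus the linear
lower bound for the Weisfeiler-Leman method does not carry over.
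\end{itemize}
\end{abstract}

\section{Invertible-map equivalences and their dimension}

The Weisfeiler-Leman method classifies the $k$-tuples of a structure by repeatedly counting
their extensions. Cai, Fürer, and Immerman~\cite{CFI} showed that $k$ has to grow linearly
with the number of vertices before this decides graph isomorphism. Their examples encode
linear equations. The invertible-map equivalences of Dawar and Holm~\cite{DH} overcome them
by comparing matrices instead of numbers.

We recall the definition. All structures are finite and relational. Let $\approx$ be an
equivalence relation on pairs $(\fA,\bar a)$ with $\bar a\in A^k$, and choose $2m$ of the $k$
positions. Each $\approx$-class $t$ gives a $0/1$-matrix $M_t^{\bar a}$ indexed by
$A^m\times A^m$, which records the substitutions at these positions that move $\bar a$
into $t$. The relation is \emph{stable} if it refines atomic types and if, whenever
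$(\fA,\bar a)\approx(\fB,\bar b)$, there is for every choice of positions and every prime $p$
an invertible matrix $S$ over $\F_p$ with
\[ S M_t^{\bar a}=M_t^{\bar b}S\qquad\text{for all }t.\]
The coarsest stable relation is $\IM k$. Two structures are equivalent if they have
equivalent tuples. The corresponding logic is $\LA k$, infinitary $k$-variable logic with all
linear-algebraic operators. As in~\cite{DGL}, operators of different characteristics may be
nested.

\begin{theorem}[\cite{DGP}]\label{thm:logic}
Two tuples are $\IM k$-equivalent if, and only if, they satisfy the same formulae of $\LA k$.
\end{theorem}

We write $\dim_r(n)$ for the least $k$ such that any two $\IM k$-equivalent structures with
at most $n$ elements and relations of arity at most $r$ are isomorphic. The number of
relations is not restricted.

\section{Generalised CFI-structures and affine relaxations}

Dawar, Grädel, and Pakusa~\cite{DGP} showed that CFI-structures over $\F_p$ resist linear
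algebra in all characteristics other than $p$. Lichter~\cite{Lichter} found CFI-structures
over $\Z_{2^i}$ that resist characteristic $2$. The two arguments were joined as follows.

\begin{theorem}[\cite{DGL}]\label{thm:DGL}
For every $k$ there are an $i$ and two non-isomorphic CFI-structures over $\Z_{2^i}$ that are
$\IM k$-equivalent.
\end{theorem}

These structures have arity four and size super-exponential in $k$. Hence $\dim_4(n)$ is
unbounded, but the resulting bound is sub-logarithmic. We prove the optimal quantitative form
of Theorem~\ref{thm:DGL}.

\begin{theorem}\label{thm:main}
For every fixed $r\ge3$ we have $\dim_r(n)=\Theta(\sqrt n)$.
\end{theorem}

Both halves of the proof work with \emph{designs}, that is, with solutions modulo $p$ of the
affine relaxation of the isomorphism problem. Dawar and Vagnozzi~\cite{DV} related the
invertible-map equivalences to the associated proof systems. Beame and Riis~\cite{BR}
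constructed designs for pigeonhole principles whose imbalance is a power of $p$. Relaxations
over $\Z$ were studied by Berkholz and Grohe~\cite{BG} and by Ó~Conghaile~\cite{OC}, and
Gkantzounis~\cite{Gk} showed that no fixed level of Ó~Conghaile's hierarchy decides graph
isomorphism.

The upper bound is the larger part of our work. Its closest relative is a theorem of
Zhuk~\cite{Zhuk}, following~\cite{BHZ}: singleton tests with level $\lfloor d/2\rfloor$ of the
affine relaxations modulo primes solve all Maltsev constraint problems, and so all coset
problems, over a domain of size $d$. We cannot apply it, since a colour class of size
$\sqrt n$ can have exponentially many permutations. We need a level that is linear in the
\emph{degree} of a permutation group, and we also have to handle colour classes that cannot be
made small.

Section~\ref{sec:lower} proves the lower bound. Sections~\ref{sec:blocks}--\ref{sec:iso} are
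independent of it and prove the upper bound, which uses the classification of finite simple
groups.

\section{CFI-structures of quadratic size}\label{sec:lower}

\begin{theorem}\label{thm:lower}
For every $k$ there are non-isomorphic $\IM k$-equivalent structures with $O(k^2)$ elements,
one ternary relation, and two binary relations.
\end{theorem}

\subparagraph{Base graphs.}
We use the following result of Kaufman, Oppenheim, and Weinberger. The complexes are the
$2$-skeleta of their $X^{(s)}_{3,p}$ for a fixed large prime $p$. The independence of the
coefficient group goes back to Dikstein and Dinur~\cite{DD}.

\begin{theorem}[\cite{KOW}]\label{thm:KOW}
There are a constant $C$ and a sequence of $2$-dimensional simplicial complexes, whose sizes
are unbounded and grow by a factor of at most $C$ per step, with the following properties.
The vertex degrees lie between $3$ and $C$, the $1$-skeleta have edge expansion at least
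$1/C$, and the first cohomology over $\Z_2$ vanishes. Over any Abelian group, a $1$-cochain
whose coboundary is non-zero on $j$ triangles differs from a cocycle on at most $Cj$ edges.
\end{theorem}

Take such a complex and replace its vertices by trees of bounded size to obtain a cubic
expander $G$. Orient its edge set $E$ and let $\Lambda\le\Z^E$ be the lattice of circulations.
It is also the lattice of $1$-cycles of the complex. So the triangles give elements
$c_1,\dots,c_N\in\Lambda$, where $N=O(|E|)$. For $U\subseteq E$, let $S(U)$ be the set of $i$
such that $c_i$ vanishes on $U$. Call $U$ \emph{small} if $|U|\le\varepsilon|E|$, for a
sufficiently small constant $\varepsilon>0$. Every small $U$ has a superset $U^+$ such that:
\begin{itemize}
\item every circulation that vanishes on $U^+$ has an odd multiple in
$\langle c_i:i\in S(U)\rangle$;
\item deleting any three sets of the form $U^+$ from $G$ leaves a \emph{big} component, one
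with more than half of the vertices.
\end{itemize}
Indeed, let $D$ be the quotient of $\Lambda/\langle c_i:i\in S(U)\rangle$ by its odd torsion.
The map $\Lambda\to D$ extends to a $1$-cochain whose coboundary is non-zero on $O(|U|)$
triangles. The first homology of the complex has odd order, so all cocycles over $D$ are
coboundaries, and these vanish on $\Lambda$. The extension can therefore be chosen with support
of size $O(|U|)$. Adding this support to $U$ gives the first property, and expansion gives the
second.

\subparagraph{The structures.}
Fix a vertex $v_0$, an order on $E$, and a power $M$ of two with $N<M\le2N$. For
$\lambda\in\Z_{2M}$, the structure $\fA_\lambda$ has universe $E\times\Z_{2M}$, the preorder
induced by $E$, and the successor relation $\{((e,x),(e,x+1))\}$. Its ternary relation lists,
for each vertex, the assignments to the three incident edges with net outflow $\lambda$ if the
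vertex is $v_0$, and $0$ otherwise. An isomorphism must translate each $\{e\}\times\Z_{2M}$,
and net outflows sum to zero. Hence $\fA_0\not\cong\fA_M$.

For small $U$, let $b_U\in\Z^E$ be a unit flow from $v_0$ to a vertex in the big component of
$G-U^+$. Let $\cB_U\subseteq\Z_{2M}^U$ consist of the restrictions of the elements of
$Mb_U+\Lambda$. Any end point in the big component of $G-U$ gives the same set. So restriction
maps $\cB_U$ onto $\cB_{U'}$ for $U'\subseteq U$. Translation by an element of $\cB_U$ is a
partial isomorphism from $\fA_0$ to $\fA_M$. We call elements of the group algebras of the
groups $\Z_{2M}^U$ \emph{compatible} if restriction maps them to each other.

\begin{lemma}\label{lem:glue}
There are compatible elements $s_U\in\F_2[\Z_{2M}^U]$, for all small $U$, such that
$s_\emptyset=1$ and $s_U$ is supported on $\cB_U$.
\end{lemma}
\begin{proof}
Write $t^c$ for $c\in\Lambda$ as an element of $\F_2[\Lambda]$, and let $R$ be the completion
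of this ring at its augmentation ideal. It is a power series ring. For $S\subseteq[N]$, let
$I_S$ be the ideal generated by the $t^{c_i}-1$ with $i\in S$, and let $K(S)=\bigwedge R^S$ be
the Koszul complex of these generators. The ideal $I_S$ contains $t^c-1$ whenever $c$ has an
odd multiple in $\langle c_i:i\in S\rangle$.

The subcomplex $\bigoplus_j I_S^{M-j}\bigwedge^jR^S$ is exact. (It is the Skoda complex,
cf.~\cite[Sect.~9.6]{Laz}.) To see this, note that a basis of $\langle c_i:i\in S\rangle$
gives a regular sequence generating $I_S$. After a change of basis of $R^S$, the generators are
this sequence followed by zeros. Since $M>N$, the graded pieces of the subcomplex for the
$I_S$-adic filtration are sums of strands of positive degree in the Koszul complex of a
polynomial ring over $R/I_S$. These are exact, and $R$ is complete. So the quotient
$\bar K(S)$ by the subcomplex is quasi-isomorphic to $K(S)$, naturally in $S$. It is
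annihilated by $I_S^M$. In particular $t^{Mc}=1+(t^c-1)^M$ acts on it as the identity whenever
$t^c-1\in I_S$.

For small $U,U'$, prolong $b_U$ inside $G-U^+$ and $b_{U'}$ inside $G-U'^+$ to a common vertex
in the big component of $G-U^+-U'^+$. Let $c(U,U')\in\Lambda$ be the difference of the two
flows. The choices change it only by circulations that vanish on $U^+$ or on $U'^+$. Using a
common vertex for three sets, we obtain
\begin{equation}\label{eq:cocycle}
t^{c(U,U')+c(U',U'')}\equiv t^{c(U,U'')}\pmod{I_S}
\qquad\text{if }S\supseteq S(U)\cup S(U')\cup S(U'').
\end{equation}
Let $\cS$ be the family of sets $S$ that contain $S(U_S)$ for some small set $U_S$, which we
fix. For $S\subseteq S'$ in $\cS$, let $\theta_{SS'}\colon\bar K(S)\to\bar K(S')$ be the
natural map multiplied by $t^{Mc(U_S,U_{S'})}$. By~\eqref{eq:cocycle}, these maps form a
commutative diagram.

Form a complex with one summand $\bar K(S')$ for every pair $S\subseteq S'$ in $\cS$, with
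homological degrees lowered by $|S'\setminus S|$. Its differential is the sum of the Koszul
differentials, the maps $\theta$ from $(S,S')$ to $(S,S'\cup\{i\})$, and the identity maps from
$(S,S')$ to $(S\setminus\{i\},S')$. Filter it by $|S|$. The piece belonging to a fixed $S$ is
the total complex of the cube of all $S'\supseteq S$. On this cube the factors $t^{Mc}$ can be
removed by rescaling. So the piece is quasi-isomorphic to
\[K(S)\otimes\bigotimes_{i\notin S}\bigl[R\to K(\{i\})\bigr].\]
Each bracket is homotopy equivalent to $R$ in degree $0$. Hence no piece has homology in
degree $-1$, and the element $1$ of the quotient piece $\bar K([N])$ lifts to a $0$-cycle.
Let $\sigma_S\in R$ represent its component at $(S,S)$. The cycle condition at the pairs
$(S,S\cup\{i\})$ yields
\[t^{Mc(U_S,U_{S'})}\sigma_S\equiv\sigma_{S'}\pmod{I_{S'}}\qquad\text{for }S\subseteq S'.\]
In particular, every $\sigma_S$ has augmentation $1$.

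Let $s_U$ be the image of $t^{M(b_U+c(U_S,U))}\sigma_S$ in $\F_2[\Z_{2M}^U]$, where $S=S(U)$.
If $U'\subseteq U$, then $c(U,U')$ agrees with $b_U-b_{U'}$ on $U'$, and restriction to $U'$
annihilates $I_{S(U')}$. Compatibility now follows from~\eqref{eq:cocycle}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Choose $G$ with $|E|=O(k)$ such that all sets of at most $3k$ edges are small. The structures
then have $O(k^2)$ elements. Relate two $k$-tuples of the same structure if they differ by a
translation from $\Lambda$. Relate a tuple of $\fA_0$ with edge set $U$ to its translates by
$\cB_U$ in $\fA_M$. We show that this equivalence relation is stable. Within one structure,
permutation matrices suffice.

For a pair across the structures, let $x_0\in\cB_{U_0}$ be the translation on the edges of the
$k-2m$ entries that are not substituted. Let $\Lambda_0$ consist of the circulations that
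vanish on $U_0$ modulo $2M$. For $|Z|\le2k$, let $\cB^0_Z$ consist of the restrictions to $Z$
of those elements of $\cB_{U_0\cup Z}$ that extend $x_0$. This is an orbit of $\Lambda_0$. We
claim that over some field of characteristic $p$ there are compatible \emph{units} $z_Z$, for
$|Z|\le k$, supported on $\cB_Z^0$.

For $p=2$, choose $x_1$ with coefficient $1$ in $s_{U_0}$. Keep the terms of $s_{U_0\cup Z}$
that extend $x_1$, translate them by a fixed circulation that moves $x_1$ to $x_0$, and
restrict to $Z$. The result has augmentation $1$ and is therefore a unit.

For odd $p$ we use semisimplicity, as in~\cite{DGP}. Adjoin a primitive $2M$-th root of unity
$\zeta$. Divide the vectors $y\in\Z_{2M}^E$ with at most $k$ non-zero entries into classes
according to the linear form they induce on $\Lambda_0$. Choose a representative $y^*$ of the
class of $y$, and put $\hat z(y)=\zeta^{\langle y-y^*,x\rangle}$, where $x\in\cB^0_Z$ and $Z$
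contains both supports. This does not depend on $x$ or $Z$. Let $z_Z$ be the element whose
value under the character $x\mapsto\zeta^{\langle y,x\rangle}$ is $\hat z(y)$. These elements
are compatible units. They have the required support because
$\hat z(y)\zeta^{-\langle y,x\rangle}$ is constant on classes.

Let $S$ act on the $m$-tuples with edge set $Z$ as $\sum_x z_Z(x)T_x$, where $T_x$ is
translation by $x$. Then $S$ is invertible. The non-zero entries of a matrix $M^{\bar a}_t$
all lie over one $2m$-tuple of edges, say with edge set $Z$, and
$T_xM^{\bar a}_t=M^{\bar b}_tT_x$ for every $x\in\cB^0_Z$. Summing with the coefficients
$z_Z(x)$ and using compatibility gives $SM^{\bar a}_t=M^{\bar b}_tS$. By the Noether-Deuring
theorem, such a matrix also exists over $\F_p$.
\end{proof}

\section{Reducing to small blocks}\label{sec:blocks}

We turn to the matching upper bound.

\begin{theorem}\label{thm:upper}
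For every fixed $r\ge2$ we have $\dim_r(n)=O(\sqrt n)$.
\end{theorem}

From now on, $\fA$ and $\fB$ have $n$ elements and arity at most $r$, and
$q=\lceil\sqrt n\rceil$. We use constants $C_0\ll C_1\ll C_2$, chosen in this order and
depending only on $r$, and we put $K=C_1q$. No implied constant depends on $C_2$.

\subparagraph{Designs and systems.}
A function $B^A\to\F_p$ has \emph{degree} at most $d$ if it is a sum of functions that each
depend on at most $d$ values of their argument. A \emph{design} of degree $d$ is a linear form
$s$ on these functions with $s(1)=1$. Equivalently, it assigns coefficients to the partial maps
of size at most $d$, consistently with restriction and with coefficient $1$ for the empty map.
Its \emph{support} is the set of partial maps with non-zero coefficient. Two designs of degree
$d$ have a \emph{composite} of degree $d$, obtained by applying them in turn to the two
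arguments of $\phi(g_2\circ g_1)$. Its support consists of composites of maps from the two
supports.

A \emph{system of width $k$} is a family $\cH$ of partial isomorphisms of size at most $k$,
from either of $\fA,\fB$ to either of them, with the following properties.
\begin{enumerate}[(S1)]
\item It contains the empty maps and is closed under restriction, inversion, and composition.
\item For $f\in\cH$ with $|f|<k$ there is a bijection $g$ between the respective universes such
that $f\cup\{a\mapsto g(a)\}\in\cH$ for all $a$.
\item For $f\in\cH$ and every prime $p$ there is a design of degree $k-|f|$ such that
$f\cup h\in\cH$ for all $h$ in its support.
\end{enumerate}

\begin{lemma}\label{lem:system}
If $\fA\IM{3k}\fB$, then there is a system of width $k$.
\end{lemma}
\begin{proof}
Take the maps $\bar a\mapsto\bar b$ of size at most $k$ that preserve all formulae of
$\LA{3k}$. Then (S1) holds. Theorem~\ref{thm:logic} provides, for such a map and a prime $p$,
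an invertible $B^k\times A^k$-matrix $S$ that intertwines all matrices definable from $\bar a$
and $\bar b$. Consider the diagonal matrices of types. Equality of their ranks gives (S2). They
also show that $S(\bar y,\bar x)\neq0$ only if $\bar a\bar x$ and $\bar b\bar y$ have the same
type. The all-ones matrix shows that all columns of $S$ have the same sum. It is non-zero
because $S$ is invertible, so we may take it to be $1$. The matrices of the maps
$\bar x\mapsto\bar x\circ\tau$, for $\tau\colon[k]\to[k]$, show that the columns are consistent
with restriction. So they form the design in (S3).
\end{proof}

We shall prove that a system of width $(C_2+4)q$ exists only if $\fA\cong\fB$.

To \emph{pin} a $j$-tuple $\bar a$, choose $(\bar a\mapsto\bar b)\in\cH$ and keep the maps of
size at most $k-j$ that remain in $\cH$ when the respective distinguished tuples are added.
This gives a system of width $k-j$.

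Two tuples of $\fA$ are \emph{conjugate} if a member of $\cH$ maps one to the other. They are
conjugate \emph{over} $\bar c$ if they are conjugate after $\bar c$ is appended to both. The
equivalence classes are \emph{orbits}, and the orbits of elements are \emph{classes}. A
partition of a class is \emph{invariant} if its equivalence relation is a union of orbits. Its
parts are \emph{blocks}. We allow blocks as entries of tuples, by using representatives. All of
this has a counterpart in $\fB$.

The tuples considered below have length $O(K)$, far less than the width. By (S2), the number of
extensions of a tuple into a given orbit depends only on the orbit of that tuple. We can
therefore use the words \emph{fixed}, \emph{primitive}, and \emph{$j$-transitive} as for
permutation groups. A \emph{base} of a set $\Delta$ of blocks is a tuple from $\Delta$ over
which all members of $\Delta$ are fixed.

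\subparagraph{Primitive partitions.}
Sun and Wilmes~\cite{SW} proved that a primitive coherent configuration on $m$ points is split
into singletons by individualising $O(m^{1/3}\log^{4/3}m)$ points and refining, unless it comes
from a complete, triangular, or lattice graph. For the last two, $O(\sqrt m)$ points suffice.

\begin{lemma}\label{lem:base}
Suppose that, over some tuple, $\Delta$ is a primitive orbit of blocks that is not
$3$-transitive. Then, over that tuple, $\Delta$ has a base of size at most $C_0q$.
\end{lemma}
\begin{proof}
We may assume that $m=|\Delta|$ is large. The orbits on pairs form a coherent configuration. By
the result just quoted, we may assume that $\Delta$ is $2$-transitive and that
$\Delta\setminus\{x\}$ is imprimitive over $x$. Choose conjugate invariant partitions of the
sets $\Delta\setminus\{x\}$ into parts of size $b$, with $2\le b\le m/2$. Say that $(x,y)$
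\emph{covers} $z$ if $y\ne z$ lie in the same part for $x$. The pairs covering $z$ form a
digraph on $\Delta\setminus\{z\}$ with all in- and out-degrees equal to $b-1$.

Choose $x_1,\dots,x_i,y_1,\dots,y_i$ independently and uniformly, and let $N_z$ count the pairs
$(x_j,y_l)$ that cover $z$. Then $\mathbb EN_z=i^2(m-1)(b-1)/m^2$, and regularity gives
$\operatorname{Var}N_z\le\mathbb EN_z+(\mathbb EN_z)^2/(m-1)$. By Chebyshev's inequality, some
tuple $\bar v$ of length $O(\sqrt{m/b})$ covers all but $m/10$ points. Over $\bar v$, covered
points have orbits of size at most $b$. By regularity again, every point is covered by a pair
of covered points. So all orbits over $\bar v$ have size at most $\min(b^3,m/2)$.

By $2$-transitivity, two given points are conjugate over a random conjugate of $\bar v$ with
probability at most $\min(b^3/m,1/2)$. A union bound shows that a base is formed by nine
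conjugates if $b\le m^{1/4}$, and by $O(\log m)$ conjugates otherwise. In both cases it has
size $O(\sqrt m)$.
\end{proof}

We shall twice use a block version of the commutator trick of Jordan and Bochert. If disjoint
sets $Y_1,\dots,Y_m$ have been identified with each other, every permutation of the indices
induces a \emph{plain} permutation of their union.
\begin{itemize}
\item[($*$)] Let $g,h$ permute the sets $Y_i$. Suppose that both move $Y_1$ to another set, and
that $Y_1$ is the only set on which both differ from the identity. Then $ghg^{-1}h^{-1}$ maps
$x\mapsto gx\mapsto hx\mapsto x$ for $x\in Y_1$ and fixes all other points of the union.
\end{itemize}

\begin{lemma}\label{lem:petals}
Let $\cH$ have width at least $C_2q$, and let $\Delta$ be a primitive invariant partition of a
class $X$ that has no base of size at most $2K$. Then there is a system of the same width in
which $X$, and possibly some other classes, are split into classes of size less than $q$,
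while the remaining classes are unchanged.
\end{lemma}
\begin{proof}
Let $m=|\Delta|>2K$. Applying Lemma~\ref{lem:base} over tuples of blocks shows that $\Delta$ is
$K$-transitive. The orbit of a $K$-tuple of distinct blocks thus has more than $n^{K/2}$
members. Hence no tuple of length at most $K/2$ fixes all of $\Delta$. Write $F(\bar a)$ for the
set of blocks of $\Delta$ that are fixed over $\bar a$.

\emph{Step 1. For tuples of length at most $K/4$, each further entry adds at most one block to
$F(\bar a)$, and $\Delta\setminus F(\bar a)$ is $4$-transitive over $\bar a$.}
Assume this for $\bar a$, put $\Delta'=\Delta\setminus F(\bar a)$ and $m'=|\Delta'|>K$, and
append $b$. Let $R_b$ be a set of pairs of distinct blocks of $\Delta'$ that is invariant over
$\bar ab$, viewed as a real vector. Let $b'$ range over the conjugates of $b$ over $\bar a$. By
$4$-transitivity, $\sum R_{b'}R_{b'}^T$ commutes with $\Sym(\Delta')$. So the $R_{b'}$ span a
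$\Sym(\Delta')$-module of dimension at most $n$. The constituents $(m'-2,2)$ and $(m'-2,1,1)$
of the module of pairs have dimension at least $m'(m'-3)/2>n$. Therefore
$R_b(i,j)=u(i)+v(j)$ for some functions $u,v$.

Some orbit $O\subseteq\Delta'$ over $\bar ab$ contains two blocks $i,j$. Take for $R_b$ the set
of pairs in $O$. Two blocks $i',j'$ outside $O$ would contradict
$R_b(i,j)+R_b(i',j')=R_b(i,j')+R_b(i',j)$. So $|\Delta'\setminus O|\le1$. Next take for $R_b$ an
orbit of pairs in $O$. Its regularity makes $u$ and $v$ constant on $O$, so $O$ is
$2$-transitive. If $O$ were not $4$-transitive, Lemma~\ref{lem:base} would give a tuple of
length at most $K/4+C_0q+1\le K/2$ that fixes all of $\Delta$.

\emph{Step 2. For tuples of length at most $K/8$ we have $F(\bar a)=\bigcup_lF(a_l)$.}
It suffices to prove $F(\bar cab)=F(\bar ca)\cup F(\bar cb)$. Add to $\bar c$ the at most two
new blocks on the right, and work over the resulting tuple with the $m'$ blocks it does not
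fix. A counterexample now has $F(a)=F(b)=\emptyset$ and $F(ab)=\{i\}$. Choose $j\ne i$ and $a'$
such that $(a',b,j)$ is conjugate to $(a,b,i)$. Then $i,j\in F(aa'b)$. By Step~1, $F(aa')$
contains exactly one of them, say $j$. Over $aa'$, the orbit of $b$ maps onto the orbit of $i$,
which has $m'-1$ members. But already over $a'j$ the orbit of $b$ has at most $n/m'$ members.
This is a contradiction.

\emph{Step 3. Automorphisms.}
Number the blocks, and call $A_i=\{a\in A:F(a)=\{i\}\}$ the $i$-th \emph{petal}. The petals have
equal size, less than $q$, and their union is a union of classes that includes $X$. Fix $j\ne1$.
For $Z$ disjoint from $A_1\cup A_j$, let $G_Z$ be the group of permutations $g$ of $A_1\cup A_j$
with $g\cup\mathrm{id}_Z\in\cH$. Subgroup chains in $\Sym(d)$ have length less than
$3d/2$~\cite{CST}. So there is a $Z$ with $|Z|\le3rq$ such that adding any $r$ elements to $Z$
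does not change $G_Z$. The members of $G_Z$, extended by the identity, are then automorphisms of
$\fA$. By Steps~1 and~2, one of them exchanges $A_1$ and $A_j$. Use it to identify these petals.
By ($*$), all even plain permutations of the petals are automorphisms. So are the odd ones,
since an $r$-tuple meets at most $r$ petals. The same holds in $\fB$.

Close $\cH$ under composition with restrictions of these automorphisms. This gives a system,
since bijections and designs can be composed. Now keep only the maps that preserve the numbers
of the petals. Property (S2) survives, because an orbit over a tuple meets equally all petals
that the tuple avoids. For (S3), transform a design by moving the image of each element plainly
into the petal with the correct number. This acts on each value separately, so it preserves the
degree, and on each map in the support it is composition with a plain permutation. The classes
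outside the petals are unchanged.
\end{proof}

The next step is a potential argument in the style of Zemlyachenko's valence
reduction~\cite{ZKT}. A class is \emph{large} if it has at least $2q$ elements, and \emph{small}
otherwise.

\begin{lemma}\label{lem:normal}
If there is a system of width $(C_2+4)q$, then there is one of width at least $C_2q$ in which
every large class $X$ has a primitive invariant partition $\Delta_X$ into blocks of size less
than $q$, whose minimum base size $\beta_X$ satisfies $|X|/q\le\beta_X\le2K$.
\end{lemma}
\begin{proof}
Let $\Phi=\sum_X\max(0,|X|-q)\le q^2$, summed over all classes. Among the systems of width
$k\le(C_2+4)q$, choose one that maximises $k-4\Phi/q$. Then $k\ge C_2q$, and pinning $j$
elements lowers $\Phi$ by at most $jq/4$. For large $X$, let $\Delta_X$ be a coarsest invariant
partition with at least two blocks. If the blocks had size at least $q$, pinning one element
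would lower $\Phi$ by at least $q$. If $\beta_X>2K$, Lemma~\ref{lem:petals} would lower $\Phi$
at no cost. Finally, pinning representatives of a base lowers $\Phi$ by at least $|X|/2$, so
$|X|\le\beta_Xq/2$.
\end{proof}

\subparagraph{Windows and admissible groups.}
Fix such a system $\cH$, and let $k$ be its width. We call $\Delta_X$ the \emph{top} of $X$. A
member of $\cH$ defined on representatives of a base induces a bijection on the whole top, which
is respected by all its extensions. The permutations of $\Delta_X$ induced in this way form a
group $H_X$. It has the same orbits on short tuples of blocks as $\cH$. So it is primitive, and
its minimum base size $b(H_X)$ is $\beta_X$. A group of degree $m$ is a \emph{giant} if it
contains $\Alt(m)$.

A \emph{cell} is a small class, a top, or a block of a top. A \emph{window} is a set of cells
that contains, with each block, its top. A partial map $f$ \emph{agrees} with a bijection $g$ on
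a window if, wherever $f$ is defined, $f(a)=g(a)$ for $a$ in a small class or block of the
window, and $f(a),g(a)$ lie in the same block for $a$ in a class whose top is in the window. The
\emph{reading set} of a window contains the elements of its small classes and blocks. For each
of its tops it also contains representatives of a fixed minimum base, or of all blocks if $H_X$
is a giant. It has $O(q)$ elements per cell.

A group $\Gamma\le\Sym(A)$ that fixes each class setwise and preserves the partitions $\Delta_X$
is \emph{admissible} if the following holds. The group $N_X$ it induces on $\Delta_X$ is a
normal subgroup of $H_X$ for every large $X$, and $\Gamma$ consists of all permutations that
preserve classes and partitions, induce elements of the groups $N_X$, and preserve some family
of relations of arity at most $r$.

\section{Mapping permutation groups to \texorpdfstring{$p$}{p}-groups}\label{sec:groups}

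Designs modulo $p$ can be rounded inside $p$-groups, as we show in Section~\ref{sec:iso}. To get
there, we map an admissible group to a $p$-group by a map of low degree. Retractions onto Sylow
subgroups are familiar from tame congruence theory~\cite{HM}. Ours must depend on few values of
their argument.

\subparagraph{Retractions.}
An \emph{atom} of a finite group is a perfect subnormal subgroup $E$ with a unique maximal
normal subgroup $E^*$. Its \emph{head} is the simple group $E/E^*$. The following facts go back
to Wielandt~\cite{Wie}.

\begin{lemma}\label{lem:atoms}
Every atom of a quotient of a finite group $\Gamma$ is the image of a unique atom of $\Gamma$.
If $E$ is an atom and $N$ a subnormal subgroup of $\Gamma$, then $E\le N$, or $N$ normalises $E$
and centralises its head.
\end{lemma}
\begin{proof}
If two subnormal subgroups $N_1,N_2$ map onto the same perfect subgroup of a quotient, then so
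does $N_1\cap N_2$. For this, pass to the preimage of that subgroup and use induction on the
subnormal defects. If $N_i\trianglelefteq G_i$, and both $N_1\cap G_2$ and $G_1\cap N_2$ map
onto it, then so does their commutator, which lies in $N_1\cap N_2$. The least subnormal
subgroup mapping onto a given atom is thus the unique atom doing so.

If $E\not\le N$, take the first term $L$ of a subnormal series from $\Gamma$ to $N$ that does
not contain $E$. It is normalised by $E$. All $L$-conjugates of $E$ map onto $EL/L$, so they
equal $E$. Hence $[E,L]\le E\cap L\le E^*$.
\end{proof}

For each non-Abelian simple group $S$ fix $T(S)\le\Aut(S)$ as follows. For $S=\Alt(a)$ with
$a\ge7$, it is generated by a transposition. For a classical group of dimension at least $20$,
it is the normaliser of a Sylow subgroup in the defining characteristic. Otherwise it is the
normaliser of a Sylow $2$-subgroup of $S$. In all cases $S\cdot T(S)=\Aut(S)$, and $S\cap T(S)$
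is solvable. For $N\trianglelefteq H$, call $P\le H$ \emph{tame on $N$} if, for each atom $E$ of
$N$, the head of $E$ can be identified with a simple group $S$ so that the normaliser of $E$ in
$P$ acts on it through $T(S)$.

\begin{lemma}\label{lem:retract}
For every finite group $\Gamma$ and prime $p$ there are a $p$-subgroup $P$, tame on $\Gamma$,
and a map $\pi\colon\Gamma\to P$ fixing $P$ pointwise, such that $\pi(gN)\subseteq\pi(g)N$ for
all $g$ and all subnormal $N$. Moreover, if $N\trianglelefteq N_1$ are subnormal and
$|N_1:N|=p$, then $P\cap N_1\not\le N$.
\end{lemma}
\begin{proof}
Identify every head with a standard copy $S$. Conjugation by $g$, from the head of $g^{-1}Eg$ to
that of $E$, is then an element $\alpha_E(g)\in\Aut(S)$. The elements with
$\alpha_E(g)\in T(S)$ for all $E$ form a subgroup $\Gamma_1$. It is solvable, because it meets
each non-Abelian composition factor of $\Gamma$ inside $S\cap T(S)$.

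The \emph{correction at $E$} replaces $g$ by $\tau g$. Here $\tau\in E$ depends only on
$\alpha_E(g)$, is chosen so that $\alpha_E(\tau g)\in T(S)$, and is $1$ if this holds already.
The correction maps each coset $gN$ of a subnormal subgroup into a single coset. Indeed, if
$g^{-1}Eg\le N$, it maps $gN$ into itself. Otherwise $\tau$ is constant on $gN$ by
Lemma~\ref{lem:atoms}. By the same lemma, it changes $\alpha_{E'}(g)$ only if $E'\le E$. So
applying all corrections, in any order in which each atom precedes the atoms it properly
contains, retracts $\Gamma$ onto $\Gamma_1$.

Write $\Gamma_1=LP$ with a Hall $p'$-subgroup $L$ and a Sylow $p$-subgroup $P$, and map $lx$ to
$x$ for $l\in L$ and $x\in P$. This also respects cosets of a subnormal subgroup $N$ of
$\Gamma_1$, since $xNx^{-1}$ is the product of its intersections with $L$ and $P$. Let $\pi$ be
the composite. For $g\in N_1$, all factors $\tau$ and $l$ that occur lie in perfect subgroups or
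$p'$-subgroups of $N_1$, and hence in $N$. Thus $\pi(g)\in gN$.
\end{proof}

\subparagraph{Primitive groups.}
For a $p$-group $P$ of degree $m$, let $\omega(P)\le m$ be the length of the radical series of
the permutation module $\F_p^m$. The next lemma says that large base size forces small $\omega$.
It is the reason why Theorem~\ref{thm:upper} has no logarithmic factor.

\begin{lemma}\label{lem:primitive}
Let $H$ be primitive of degree $m$, let $N\trianglelefteq H$, and let $P\le H$ be a $p$-group
that is tame on $N$. Then $b(N)\omega(P)=O(m)$. If $H$ is not a giant, then
$b(N)^2\omega(P)=O(m)$, and $a\,\omega(P)=O(m)$ for every composition factor $\Alt(a)$ of $H$.
\end{lemma}

The proof uses the O'Nan-Scott theorem, standard facts on coprime action~\cite{Gor}, and the
following results. Here $\mu(S)$ is the least degree of a faithful action of a non-Abelian
simple group $S$.
\begin{itemize}
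\item Jennings' formula~\cite{Jen} for the radical length of $\F_p[P]$ implies
$\omega(P)\le1+\exp(P)\log_2^2|P|$.
\item A primitive group $H$ of degree $m$ has $\log|H|=O(\log^2m)$, unless
$\Alt(a)^t\le H\le\Sym(a)\wr\Sym(t)$ with $a\ge7$, acting on the $m=\binom as^t$ tuples of
$s$-sets~\cite{Mar}. In all cases $b(H)=O(\log|H|/\log m)$~\cite{DHM}.
\item We have $|\mathrm{Out}(S)|=O(\log|S|)$. If $S$ is classical of dimension $d\ge20$ over
$\F_u$, then $\mu(S)\ge u^{d/2}$, and elements of prime power order in a Borel subgroup have
order at most $du^2$. If $S$ is neither of this kind nor alternating, then
$|\Aut(S)|\le\mu(S)^{O(1)}$. The degree of an alternating section of $\mathrm{GL}_d(\ell)$ is
bounded in terms of $d$. See~\cite[Ch.~5]{KL}.
\end{itemize}

\begin{proof}
We may assume that $m$ is large. If $H$ is a giant, then $N=1$ or $|P|\le2$.

Suppose that $H$ acts on tuples of $s$-sets as above, with $s\le a/2$ and $st\ge2$. The module
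embeds into the $st$-th tensor power of $\F_p^{at}$, so $\omega(P)\le ast^2$. Alternating
composition factors have degree at most $at$, and $a^2st^3=O(m)$. If $N\ne1$, then $N$ contains
$\Alt(a)^t$, and tameness gives $|P|\le4^t$ and $\exp(P)\le2t$. Also $b(H)\le2at$
by~\cite{CST}. Hence $b(N)^2\omega(P)=O(a^2t^5)=O(m)$.

In the remaining case $b(N)$, $a$, and $\log|P|$ are $O(\log^2m)$. We are done unless some
$x\in P$ has order greater than $m^{0.9}$. We show that $b(N)$ and $a$ are then bounded.

If the socle of $H$ is $S^t$ with $S$ non-Abelian, a power of $x$ induces on some factor an
inner automorphism of order greater than $m^{0.8}$. So $\mu(S)>m^{0.8}$. By the O'Nan-Scott
theorem $m\ge\mu(S)^{t/2}$, and hence $t\le2$.

Otherwise $H=\F_\ell^d\rtimes H_0$ with $\ell$ prime and $H_0$ irreducible. We may assume that
$d$ is large. Then $p\ne\ell$, as $\ell$-elements have order at most $\ell(d+1)$, and we may
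take $x\in H_0$. If $e$ is the order of $\ell$ modulo $p$, then $x$ has order at most
$d\ell^{\max(e,2)}$. So $e>d/2$. The Sylow $p$-subgroups of $H_0$ are therefore cyclic, and an
element $x_0\in\langle x\rangle$ of order $p$ has an irreducible submodule of dimension
greater than $d/2$.

We claim that $x_0$ centralises $L=O_{p'}(H_0)$. Let $R$ be an $x$-invariant Sylow subgroup of
$L$ for a prime other than $\ell$. If $x_0$ acts non-trivially on $R$, it does so on a critical
subgroup of $R$, which has class at most two. A subgroup of index at most $d$ in
$\langle x\rangle$ fixes all homogeneous components of the critical subgroup over
$\overline{\F}_\ell$, and acts faithfully on its image $\bar R$ on one of them. The centre of
$\bar R$ consists of scalars and has index at most $d^2$. By coprimality the action on
$\bar R/Z(\bar R)$ is faithful. So $x$ has order at most $d^3$, which is false. Consequently
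$C_L(x_0)$ has $\ell$-power index in $L$, and $[L,x_0]\le O_\ell(H_0)=1$.

A minimal normal subgroup of $H_0/L$ has non-trivial cyclic Sylow $p$-subgroups, so it is simple
and contains $x_0L$. By the claim, the normal closure $E$ of $x_0$ in $H_0$ is thus cyclic or
quasisimple. It is irreducible by Clifford's theorem, so its centraliser lies in a field with at
most $m$ elements. If $E$ is cyclic, then $H_0\le\Gamma\mathrm L_1(m)$, so $H$ is solvable and
$b(H)\le3$. Otherwise $\F_\ell^d\rtimes E$ is an atom, and $x$ acts faithfully on its head $S$.

In both remaining situations, $S$ is the only non-Abelian composition factor of $H$, we have
$\mu(S)\le m$ and $|H|\le m^2|\Aut(S)|^2$, and a power of $x$ induces on the head of an atom an
inner automorphism of order greater than $m^{0.8}$. So $S$ is not alternating. If $S$ is not
classical of dimension at least $20$, then $|H|\le m^{O(1)}$ and $b(H)=O(1)$. If it is, then
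$du^2\le u^{0.4d}\le m^{0.8}$ for its parameters $d,u$, so by tameness the atom does not lie in
$N$. With a non-Abelian socle, $N$ then centralises a transitive normal subgroup, and
$b(N)\le1$. In the affine case, $N\cap H_0$ centralises $E$, and $b(N)\le2$.
\end{proof}

\subparagraph{A map of low degree.}
A matrix representation $w\mapsto(w_{ij})$ over $\F_p$ is \emph{weighted of height $L$} if its
indices have weights in $\{0,\dots,L\}$ and $w_{ij}=\delta_{ij}$ unless $\wt(i)>\wt(j)$. In the
latter case the entry $w_{ij}$ has \emph{weight} $\wt(i)-\wt(j)$.

\begin{lemma}\label{lem:map}
Let $\Gamma$ be admissible and let $p$ be a prime. Let $\Gamma^\circ$ be $\Gamma$ if $p=2$, and
the set of squares in $\Gamma$ otherwise. There are $P$ and $\pi$ as in Lemma~\ref{lem:retract},
a $p$-group $W$ with $P\le W\le\Sym(A)$, and a map $\Pi\colon A^A\to W$ with the following
properties.
\begin{enumerate}[(a)]
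\item $W\cap\Gamma$ is the stabiliser in $W$ of a family of $\Gamma$-invariant relations of arity
at most $r$.
\item If the restriction of $g$ to the reading set of a window agrees on that window with
$\gamma\in\Gamma^\circ$, then $\Pi(g)$ agrees there with $\pi(\gamma)$. For $a$ in a small class
or block of the window, $\Pi(g)(a)$ depends only on this restriction.
\item In a suitable basis, the representation of $W$ on $\F_p^A$ is weighted of height $O(q)$,
and the degree of each entry of $\Pi(g)$, as a function of $g$, is at most its weight.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{The forest.}
We build a $\Gamma$-invariant forest whose nodes are subsets of $A$. The roots are the
$\Gamma$-orbits. An orbit in a large class $X$ with $N_X\ne1$ is \emph{wide}. It meets every
block, and these intersections are its children. The children of any other node $u$ with $|u|>1$
are the maximal blocks of a block system of its stabiliser $\Gamma_u$. All nodes except wide
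roots have fewer than $2q$ elements.

Let $u$ have $m_u$ children. Let $H_u$ be the primitive group induced on them by $\Gamma_u$,
except that $H_u=H_X$ for a wide root. Let $\Gamma[u]$ be the subgroup that fixes each child of
$u$ and each child of an ancestor of $u$. It is subnormal in $\Gamma$. If $u$ has parent $v$, let
$N_u\trianglelefteq H_u$ be the group induced by $\Gamma[v]$. For a root, let $N_u=H_u$. Let
$P_u\le H_u$ be induced by $P\cap\Gamma_u$. By Lemma~\ref{lem:atoms}, $P_u$ is tame on $N_u$. Put
$\omega_u=\omega(P_u)$.

Identify the sets of children of nodes in the same $P$-orbit by elements of $P$. Let $W$ be the
iterated wreath product whose elements are given by an arbitrary \emph{label} $w_u\in P_u$ at
each inner node. It contains $P$. An element of $W$ that preserves the partitions $\Delta_X$
induces elements of the groups $N_X$. This proves (a).

\emph{Giant tops.}
Consider a wide orbit with $N_X\ge\Alt(m)$, where $m=|\Delta_X|\ge9$. Let $E$ be the atom of
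$\Gamma$ that maps onto $\Alt(m)$. By uniqueness, $E$ is normal and lies in no other atom. Number
the blocks so that $\alpha_E(g)$ is the permutation induced by $g$. Then $P$ induces at most a
transposition. Let $Y$ be a child of the root. Call the orbit \emph{split} if the pointwise
stabiliser of $Y$ acts non-trivially on the top. Being normal in $\Gamma_Y$, it then induces at
least $\Alt(m-1)$.

Suppose that the orbit is not split. We claim that on every path from its root to a leaf there is
a node $u$, other than the root, with
\begin{equation}\label{eq:gain}\omega_u=O(m_u/m).\end{equation}
Let $\theta\colon\Gamma_Y\to\Sym(m-1)$ be the action on the other blocks. Let $L$ be the kernel of
$\Gamma_Y$ on the last level of the tree below $Y$ for which $\theta(L)\ne1$. This is not the
level of the leaves, and $\theta(L)\ge\Alt(m-1)$. For $u$ on this level, let $L_u$ be the kernel
of $\Gamma_u\to H_u$. The groups $L\cap L_u$ are normal in $L$, and $\theta$ is trivial on their
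intersection. Taking iterated commutators, we see that $\theta$ is trivial on one of them, and so
on all of them by conjugacy. As $[L,L_u]\le L\cap L_u$, it follows that $\theta(L_u)=1$. So the
restriction of $\theta$ to $\Gamma_u$ factors through $H_u$, and $\Alt(m-1)$ is a composition
factor of $H_u$. If $H_u$ is a giant, then $m_u=m-1$ and $|P_u|\le2$. Otherwise
Lemma~\ref{lem:primitive} applies. This proves~\eqref{eq:gain}.

Now consider all split orbits with the same atom $E$, and let $Y_i$ be the union of their
children with number $i$. We claim that, for a suitable identification of the $Y_i$, the group
$E$ induces all even plain permutations. Let $I$ be a set of five numbers, and consider the
subgroup of $\Gamma$ that fixes the numbers outside $I$. Its intersections with $E$, and with the
pointwise stabiliser of any one child numbered outside $I$, are normal in it and induce at least
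$\Alt(I)$. By taking commutators, so does the intersection of all these groups. Thus $E$ contains
an element $g$ supported on $Y_1,\dots,Y_5$ with $gY_1=Y_2$, where supports are taken within the
union of the $Y_i$. For $i\ge6$ it contains an element $h_i$ with $h_iY_1=Y_i$ whose support
avoids $Y_2,\dots,Y_5$. Identify the sets by $g$ and the $h_i$. Then ($*$) gives the plain cycles
$(1\,2\,i)$ for $i\ge6$. For $i=3,4,5$, repeat this with the plain cycle $(1\,2\,6)$ as $g$ and
with $I=\{1,3,4,5,7\}$. This proves the claim.

In the construction of $\pi$, we carry out the corrections at these atoms first, and we use
elements $\tau$ that act plainly.

\emph{The map $\Pi$.}
For each inner node $v$ other than a wide root, choose an element in each member of a minimum
base of $N_v$. The \emph{data} of $g\in A^A$ at $u$ consist of its values at the elements chosen
for $u$ and its ancestors, with the following additions. In a wide orbit that is not split, add
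the blocks into which $g$ maps the representatives of the fixed base of the top. In a split
orbit, add the value at one fixed element of the child $Y\supseteq u$ of the root, unless $u$ is
the root, and add a \emph{sign}. For $p=2$, the sign is the parity of the number of inversions
among the block numbers of the images of the representatives. It is a function of degree two. For
odd $p$, the sign is declared to be even. Note that it is the true sign for all
$\gamma\in\Gamma^\circ$.

The data of $\gamma\in\Gamma^\circ$ at $u$ determine the label of $\pi(\gamma)$ at $u$. Outside
split orbits they determine $\gamma\Gamma[u]$, and hence $\pi(\gamma)\Gamma[u]$. In a split
orbit, an element with the same data has the form $\gamma\nu\nu'$. Here $\nu\in E$ acts plainly,
fixing $Y$ if $u$ is not the root, and $\nu'\in\Gamma[u]$. The corrections preceding the one at
$E$ multiply $\gamma$ and $\gamma\nu$ by the same elements. After the correction at $E$, the two
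results agree on the top and on $Y$, so they lie in one coset of $\Gamma[u]$. The later steps
preserve this.

Let $\Pi(g)$ have the label of $\pi(\gamma)$ at $u$ if $g$ has the same data at $u$ as some
$\gamma\in\Gamma^\circ$, and the label $1$ otherwise. Then (b) holds. Put $\beta_u=b(N_u)$,
except that $\beta_u=3$ for the root of a split orbit. Any function of the labels of $\Pi(g)$ at
$u$ and its ancestors has degree at most $c_u$, the sum of the $\beta_v$ over these nodes.

\emph{The weights.}
We construct the basis for the module of each $P$-orbit of nodes, going down from the roots.
Suppose that the orbit $O$ of $u$ has a basis $(e_i)$ of height $L$. An orbit of children has the
form $O\times O'$, where $O'$ is an orbit of $P_u$. On its module, $w$ acts as
\[w^O\otimes1+\sum_{v\in O}w^OE_{vv}\otimes(w_v-1),\]
where $E_{vv}$ is the projection onto $v$. Choose a basis $(f_j)$ of $\F_p^{O'}$ adapted to the
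radical series, with depths $0\le\delta(j)<\omega_u$. Give $e_i\otimes f_j$ the weight
$\wt(i)+\delta(j)(L+c_u)$. The entries of the first term keep their weights. The non-zero entries
of the sum have weight at least $c_u$ and degree at most $c_u$. (If $c_u=0$, the sum vanishes.)
The new height is $\omega_uL+(\omega_u-1)c_u$. So along a path $u_1,\dots,u_d$ of inner nodes the
final height is at most
\[\sum_j\beta_{u_j}\prod_{i\ge j}\omega_{u_i}.\]
By Lemma~\ref{lem:primitive} and $\omega_u\le m_u$, the $j$-th term is $O(|u_j|)$. The terms other
than that of a wide root therefore sum to $O(q)$.

It remains to bound the term of a wide root with $m$ children of size $y<q$. If $H_X$ is not a
giant, then $y\le\beta_Xq/m$ by Lemma~\ref{lem:normal}. The term is at most
$\beta_X^2\omega_{u_1}q/m$, which is $O(q)$ by Lemma~\ref{lem:primitive}. For a giant with
$m\le8$, or for a split orbit, it is $O(y)$. Otherwise it is at most $2m\cdot O(y/m)$
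by~\eqref{eq:gain}.
\end{proof}

\section{Constructing an isomorphism}\label{sec:iso}

We begin with an effective Nullstellensatz for $p$-groups. Its proof lowers the weights of all
equations at once, in the manner of the Néron blow-ups of group schemes~\cite{WW}.

\begin{lemma}\label{lem:null}
Let a finite group $W$ have a weighted representation of height $L$. Let $\cF_d$ be the span of
the products of entries of total weight at most $d$, as functions on $W$. If $\mu,\mu'$ are row
vectors such that $\mu w=\mu'$ has no solution in $W$, then $1=\sum_j(\mu w-\mu')_j\,h_j(w)$ for
some $h_j\in\cF_{2L}$.
\end{lemma}
\begin{proof}
We may assume that the representation is faithful. Then $(\cF_d)$ is a \emph{filtration} in the
following sense. It increases from the constants $\cF_0$ to all functions,
$\cF_d\cF_e\subseteq\cF_{d+e}$, and for $f\in\cF_d$ the function $f(vw)$ lies in
$\sum_i\cF_i\otimes\cF_{d-i}$. We first prove a statement about arbitrary filtrations.

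\emph{Claim. Let $\phi_j\in\cF_{d_j}$ with $d_j\le L$ and $\phi_j(1)=0$. Suppose that
\[\phi_j(vw)=\phi_j(w)+\sum_i\phi_i(v)\rho_{ij}(w)\quad\text{with }\rho_{ij}\in\cF_{d_j-d_i}.\]
Then every $f\in\cF_D$ that vanishes at the common zeros of the $\phi_j$ lies in
$\sum_j\phi_j\cF_{D+L-d_j}$.}

We use induction on $L$. Functions $\phi_j$ with $d_j=0$ vanish and can be dropped, which settles
$L=0$. The associated graded algebra of $(\cF_d)$ is a connected commutative Hopf algebra. Since
$f^p=f$ for all functions, its elements of positive degree have $p$-th power zero. Such a Hopf
algebra is a truncated polynomial algebra $\F_p[t_1,\dots,t_N]/(t_1^p,\dots,t_N^p)$ on any minimal
set of homogeneous generators~\cite[Sect.~11.4]{Wat}.

The classes of the $\phi_j$ in degree $d_j$ generate a Hopf ideal $J$. Choose functions $y_i$
among the $\phi_j$ whose classes form a basis of the image of $J$ in the space of indecomposables.
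Complete them by functions $x_i$ to a minimal generating set. The quotient by $J$ is the truncated
polynomial algebra on the $x_i$. Comparing dimensions shows that the classes of the $y_i$ generate
$J$. The monomials in $x,y$ with exponents below $p$ and weight at most $d$ form a basis of
$\cF_d$. In particular $(x,y)$ maps $W$ bijectively onto $\F_p^N$. On $Z=\{y=0\}$ we thus have:
\begin{enumerate}[(i)]
\item each $\phi_j$ coincides on $Z$ with a member of $\cF_{d_j-1}$;
\item a member of $\cF_d$ that vanishes on $Z$ lies in $\sum_j\phi_j\cF_{d-d_j}$.
\end{enumerate}

The $\phi_j$ with $d_j=1$ are homomorphisms and are linear combinations of the $y_i$. Their common
kernel $W'$ is therefore a subgroup containing $Z$. On $W'$, let $(\cF'_d)$ be generated
multiplicatively by the restrictions of the $\cF_d$, in weight $d$, and by the $\phi_j$, in weight
$d_j-1$. The formula for $\phi_j(vw)$ shows that this is a filtration. By induction,
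$f=\sum\phi_jh_j$ on $W'$ with $h_j\in\cF'_{D+L-d_j}$. By (i), the same equation holds on $Z$ with
$h_j\in\cF_{D+L-d_j}$. Applying (ii) to the difference of its two sides proves the claim.

Now order the coordinates by decreasing weight. Let $j$ be least such that the first $j$ equations
have no common solution. Translations preserve each $\cF_d$, so we may assume that $w=1$ solves
the first $j-1$ of them. These then read $\phi_i=0$, where $\phi_i(w)=(\mu w-\mu)_i$. They satisfy
the hypothesis of the claim with $d_i=L-\wt(i)$, and they define a subgroup. On this subgroup,
$\phi_j$ is a homomorphism to $\F_p$ that omits the value $b=\mu'_j-\mu_j$. So $\phi_j$ vanishes
there and $b\ne0$. By the claim, $\phi_j\in\sum_{i<j}\phi_i\cF_{2L}$. Finally,
$b=\phi_j-(\mu w-\mu')_j$.
\end{proof}

\subparagraph{Enlarging windows.}
Fix the bijections induced on at most $r$ tops by a map in $\cH$ from $\fA$ to $\fB$. Let $\cG$ be
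the family of maps from $\fA$ to $\fB$ of size at most $k/2$ that have an extension in $\cH$
inducing these bijections. Let $C=c\Gamma$ be a coset of an admissible group, where
$c\colon A\to B$ respects classes and blocks and acts on each top like a member of $\cH$. Call $C$
\emph{$j$-dense} for $\cG$ if, for each $f\in\cG$ and each window of at most $j$ cells, $f$ agrees
on the window with a member of $C$.

\begin{lemma}\label{lem:boost}
If $4r\le j<12r$ and $C$ is $j$-dense for $\cG$, then $C$ is $(j+1)$-dense for $\cG$.
\end{lemma}
\begin{proof}
Take $f\in\cG$ and a window of $j+1$ cells. At least half of its cells are not the top of one of
its blocks. Let $Z,Z_1,Z_2$ be three such cells, and let $V$ be the window without $Z$. Extend $f$
in $\cH$ to the reading sets of the window and of the prescribed tops, so that it induces the
prescribed bijections. By density, some $c\in C$ agrees with this extension on $V$. Identify $B$
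with $A$ by $c$. The extension is then the identity on $V$ and induces a permutation $z$ of $Z$.
Write $\Gamma_{(V)}$ for the subgroup acting trivially on $V$, and let $Q$ be the group it induces
on $Z$. We have to show that $z\in Q$.

Call a partial map \emph{good} if it agrees on each window of at most $j$ cells with an element of
$\Gamma$. A design \emph{realises} $z'\in\Sym(Z)$ if its support consists of good maps that agree
with the identity on $V$ and with $z'$ on $Z$. By (S3) and density, $z$ is realised in degree
$\lfloor k/4\rfloor$ modulo every prime. The elements of $Q$ are realised by evaluations. Composing
designs, we realise every element of $\langle Q,z\rangle$.

Let $D$ be the intersection of the groups induced on $Z$ by $\Gamma_{(V\setminus\{Z_1\})}$ and
$\Gamma_{(V\setminus\{Z_2\})}$. By density, $z\in D$. Commutators of elements from these two groups
act trivially on $V$, so $[D,D]\le Q\le D$. Suppose that $z\notin Q$, and choose
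$Q<Q_1\le\langle Q,z\rangle$ with $|Q_1:Q|$ equal to a prime $p$. Let $\Gamma_0$ be the kernel of
$\Gamma$ on the top of $Z$ if $Z$ is a block, and $\Gamma_0=\Gamma$ otherwise. Pointwise stabilisers
of windows are subnormal in $\Gamma$. Hence so are the preimages of $D$, $Q_1$, and $Q$ in
$\Gamma_0$. Apply Lemma~\ref{lem:map} for $p$. By the last assertion of Lemma~\ref{lem:retract},
some $y\in P\cap\Gamma_0$ induces an element of $Q_1\setminus Q$. Let $s$ be a design modulo $p$
that realises this element.

If $p$ is odd, replace $y$ by $y^2$, and replace $s$ by the design that maps $\phi$ to the value of
$s$ at $g\mapsto\phi(g\circ g)$. This halves the degree. A good map agrees with a single element of
$\Gamma$ on a window of $2r$ cells together with the image of that window. So for every $p$ we now
have a design $s$ of degree $\lfloor k/8\rfloor$ whose support agrees with elements of
$\Gamma^\circ$ on all windows of at most $2r$ cells, with $1$ on $V$, and with
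$y\in P\cap\Gamma^\circ$ on $Z$. Moreover, $y$ still induces an element outside $Q$.

Consider the following conditions on $w\in W$. It preserves the relations in
Lemma~\ref{lem:map}(a), it is trivial on $V$, and it agrees with $y$ on $Z$. They have no solution.
Each of them says that $w$ maps one given relation of arity at most $r$ onto another. So they can be
written as $\mu w=\mu'$ in a direct sum of tensor powers of $\F_p^A$ with at most $r$ factors. This
representation is weighted of height $O(q)$. By Lemma~\ref{lem:null} and Lemma~\ref{lem:map}(c),
after a change back to the standard basis,
\[1=\sum_i\psi_i(\Pi(g))\,h_i(g)\qquad\text{for all }g\in A^A.\]
Here the $\psi_i$ are the standard coordinates of $\mu w-\mu'$, and the $h_i$ have degree $O(q)$.

By Lemma~\ref{lem:map}(b), $\psi_i(\Pi(g))$ depends only on the values of $g$ on the reading set of
a window of at most $2r$ cells. Add to this set the reading set of $V\cup\{Z\}$. If the restriction
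of $g$ to the resulting set of $O(q)$ elements is part of a map in the support of $s$, then
$\psi_i(\Pi(g))=0$. Indeed, $\pi(\gamma)\in\Gamma$ preserves the relations in (a), while $\pi(1)=1$
and $\pi(y)=y$. Since $C_2$ is large, $s$ therefore annihilates every summand. This contradicts
$s(1)=1$.
\end{proof}

We can now assemble an isomorphism.

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Suppose that $\fA\IM{3(C_2+4)q}\fB$. Lemmas~\ref{lem:system} and~\ref{lem:normal} give the system
$\cH$. We use the following step repeatedly. Let $C$ be $12r$-dense for $\cG$. Impose a condition on
a window of at most $2r$ cells that is satisfied by all members of $\cG$ defined on its reading set.
The members of $C$ that satisfy it are $4r$-dense, since we can add this window to any other. If
they form a coset of an admissible group, Lemma~\ref{lem:boost} makes them $12r$-dense again.

Let $\cG_0$ be the family for which no top is prescribed. Start with the coset $C$ of all bijections
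that respect classes and blocks and act on each top like a member of $\cH$. It is $12r$-dense for
$\cG_0$. Let $R$ be a relation symbol and let $X_1,\dots,X_l$ be classes, where $l\le r$ is the
arity of $R$. We show that density is kept when $C$ is replaced by the set $C'$ of its members that
preserve $R$ and its complement on $X_1\times\dots\times X_l$.

Let $f\in\cG_0$. Prescribe the tops of the large $X_i$ as some extension of $f$ does. Then $f$
belongs to the resulting family $\cG$, and $C$ is $12r$-dense for $\cG$. The bijections induced by
$\cG$ on any top $\Delta_X$ form a coset of a normal subgroup of $H_X$, namely of the group induced
by the maps that are trivial on the prescribed tops. Impose membership in these cosets, one top at a
time. All groups that arise are normal in the group of $C$, which induces the full groups $H_X$ by
density. So they are admissible.

The remaining bijections all map the blocks of the $X_i$ in the same way. Now impose preservation of
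$R$ and its complement on one $l$-tuple of blocks or small classes at a time. Each step gives a
coset of the stabiliser of one further relation. By density, the groups induced on the tops no
longer change, so these groups are admissible as well. We end with a subset of $C'$ that is
$12r$-dense for $\cG$. As $f$ was arbitrary, $C'$ is $12r$-dense for $\cG_0$. In particular, it is a
coset of an admissible group.

After treating all relation symbols and all tuples of classes, we have a non-empty set of
isomorphisms.
\end{proof}

Theorems~\ref{thm:lower} and~\ref{thm:upper} together prove Theorem~\ref{thm:main}.

\section{Conclusion}

Theorem~\ref{thm:main} answers the quantitative question of~\cite{DGL} for every fixed arity
$r\ge3$, which includes the arity of the structures used there. It also gives the exact order of
the number of variables that linear-algebraic logic needs. The structures $\fA_0$ and $\fA_M$ can be
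told apart in polynomial time, by choosing an origin on each cycle and adding up the prescribed
outflows. Theorem~\ref{thm:logic} thus yields the following.

\begin{corollary}
Every property of $n$-element structures of bounded arity is definable in $\LA k$ with
$k=O(\sqrt n)$. Some polynomial-time property of ternary structures requires $k=\Omega(\sqrt n)$.
\end{corollary}

For graphs, our upper bound rules out the linear growth known from the Weisfeiler-Leman method. Our
lower bound loses a factor in the encoding. Replace each triple of the ternary relation by a vertex
adjacent to its entries, and each successor pair by a path with two inner vertices. Colour the
vertices by their role and by the underlying edge or vertex of $G$. This gives $O(k^3)$ vertices.
Each of them is moved according to the translations on at most three edges, so the proof of
Theorem~\ref{thm:lower} applies with $3k$ edges in place of $k$.

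\begin{corollary}
The least $k$ for which $\IM k$ coincides with isomorphism on vertex-coloured graphs with at most
$n$ vertices is $\Omega(n^{1/3})$ and $O(n^{1/2})$.
\end{corollary}

We have not determined the exponent for graphs. Our construction would reach $1/2$ if addition
modulo $2^i$ could be simulated by a graph gadget with $O(2^i)$ vertices instead of $O(4^i)$. We do
not know whether this is possible.

\end{document}
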